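# Anabelian Geometry without Fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In higher dimension, Grothendieck's anabelian conjecture over fields of characteristic zero has been proved mainly for iterated fibrations in hyperbolic curves. We prove its isomorphism form over sub-$p$-adic fields for all smooth $K(\pi,1)$ varieties that are quasi-finite over a product of hyperbolic curves. This settles the $K(\pi,1)$ case of a problem of Schmidt and Stix. We also prove it for projective $K(\pi,1)$ varieties with enough $1$-forms, for instance those with ample and globally generated cotangent bundle. Both results have pro-$p$ versions.

## 1. Introduction

### 1.1. Anabelian varieties of higher dimension

Grothendieck [Gro83] predicted that the isomorphisms between suitable varieties over a finitely generated field can be read off from their arithmetic fundamental groups. For hyperbolic curves this is due to Tamagawa [Tam97] and Mochizuki [Moc99]. For *hyperbolic polycurves*, that is, iterated families of hyperbolic curves, it was proved by Mochizuki in dimension two, by Hoshi [Hos14] up to dimension four, and by Carlson [Car26] in every dimension. These proofs apply the theorem for curves to the steps of a fibration.

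Schmidt and Stix [SS16] studied varieties with no given fibration. Let $X$ and $Y$ be smooth locally closed subvarieties of products of hyperbolic curves over a finitely generated field of characteristic zero. They show that the map from $\operatorname{Isom}_k(Y,X)$ to the isomorphisms of étale homotopy types over $k$ has a functorial retraction. They express the hope that the kernel of this retraction is trivial, and they prove it for a class of polycurves. In general they obtain only that the kernel acts on the fundamental group by class-preserving automorphisms.

We show that the kernel is trivial for all $K(\pi,1)$ varieties in their class. The argument works over sub-$p$-adic fields, and it also applies to varieties without any given map to a curve.

### 1.2. The main result

Fix a prime $p$ and a set of primes $\Sigma\ni p$. Subfields of finitely generated extensions of $\mathbb Q_p$ are called *sub-$p$-adic*.

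For a smooth variety $X$ over a field $k$ of characteristic zero, let $\tilde X\to X_{\bar k}$ be the maximal pro-$\Sigma$ Galois étale cover. Its Galois groups over $X_{\bar k}$ and over $X$ form an exact sequence
$$1\to\Delta_X\to\Pi_X\to G_k\to1 .$$
A *finite level* of $X$ is a quotient of $\tilde X$ by an open subgroup of $\Pi_X$, viewed over its field of constants. A property holds *virtually* if it holds for some finite level.

We call $X$ *aspherical* if $H^i(\tilde X,\mathbb F_p)=0$ for all $i>0$. When $\Sigma$ consists of all primes, $\Pi_X$ is the étale fundamental group and every étale $K(\pi,1)$ is aspherical.

Let $\bar X$ be a smooth compactification and $TX$ the total space of the tangent bundle. The differential of the Albanese map is a morphism
$$\theta\colon TX\longrightarrow V_X=H^0(\bar X,\Omega^1)^\vee .$$
We say that $X$ has *enough $1$-forms* if $\theta$ is semismall over some dense open $X^\circ\subset X$, meaning that
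$$\dim\,(TX^\circ\times_{V_X}TX^\circ)\le 2\dim X .$$

**Theorem A.** *Let $X$ and $Y$ be smooth aspherical varieties over a sub-$p$-adic field $k$. Assume that one of the following holds.*

*(a) Each of $X$, $Y$ virtually admits a quasi-finite morphism to a product of hyperbolic curves.*

*(b) Each of $X$, $Y$ is projective and virtually has enough $1$-forms.*

*Then the natural map*
$$\operatorname{Isom}_k(Y,X)\longrightarrow \operatorname{Isom}_{G_k}(\Pi_Y,\Pi_X)/\Delta_X$$
*is bijective, where $\Delta_X$ acts by conjugation.*

**Remarks 1.1.**

1. For $K(\pi,1)$ varieties and $\Sigma$ the set of all primes, the target is the set of isomorphisms of étale homotopy types considered in [SS16]. Thus (a) shows that the retraction of [SS16, Theorem 1.2] is bijective for these varieties.

2. A projective variety with ample and globally generated cotangent bundle has enough $1$-forms. So does a projective surface of irregularity at least $4$ whose Albanese image is a surface of general type (Lemma 2.2).

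3. Neither kind of hypothesis can be omitted. Abelian varieties are aspherical and violate the conclusion. Smooth ample divisors in a product of three proper hyperbolic curves satisfy (a), and they all have the same fundamental group.

4. For $\Sigma=\{p\}$, the theorem applies to explicit surfaces that are not hyperbolic polycurves (§8).

5. Arithmetic compact ball quotients with positive first Betti number satisfy (b) for $\Sigma$ the set of all primes, by a theorem of Eyssidieux [LP24, Theorem 24]. Their asphericity would follow from goodness of the lattices in the sense of Serre, which we do not prove. We also do not claim that every polycurve satisfies (a) or (b).

### 1.3. Outline of the proof

The graph of an isomorphism $\alpha\colon\Pi_Y\to\Pi_X$ defines a profinite étale cover $Z_\alpha\to X\times Y$. We need a section of $Z_\alpha\to Y$. The fibres of this map are copies of $\tilde X$, so they are acyclic.

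As in [Moc99], Hodge–Tate theory turns $\alpha$ into an isomorphism $\beta$ between spaces of $1$-forms. In §3 we show that the forms $\omega-\beta\omega$ become infinitely $p$-divisible at every $p$-adically valued point of $Z_\alpha$. This lowers the cohomological dimension of the residue fields. In §4 we pass from these pointwise bounds to a global vanishing theorem.

Put $m=\dim Y$, and let $W\subset X\times Y$ be the union of the $m$-dimensional subvarieties on which all $\omega-\beta\omega$ vanish. In §5, after shrinking $X$ and $Y$, we study maps
$$H^{2m+2}_c(Z_\alpha|_{X^\circ\times Y^\circ})\xrightarrow{\ \rho\ }H^{2m+2}_c(Y^\circ)\xrightarrow{\ \iota\ }H^{2m+2}_c(Z_\alpha|_W)$$
with coefficients in $\mathbb Q_p/\mathbb Z_p(m+1)$. The map $\rho$ exists by asphericity, and a holomorphic top form shows that it is surjective. The composite is bijective by the vanishing theorem. So $\iota$ is bijective, which forces $Z_\alpha|_W\to Y^\circ$ to have exactly one section. This section gives a birational map. We extend it in §6 and descend it to the given field in §7.

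Several ingredients come from earlier work. Covers attached to a section were used in [Tam97] and [Moc99]. Bounding the cohomology of a tower by the Krull dimension of an adic space is an idea of Scholze [Sch15], and He [He24] developed a version based on perfectoid residue fields. The twisting argument in Lemma 3.2 goes back to Tate and Kahn [Kah93]. Carlson [Car26] also uses that classes of top Hodge–Tate weight survive on open subsets. We use no earlier anabelian theorem.

### 1.4. Notation and conventions

Varieties are separated and geometrically integral, and cohomology is étale cohomology. For a point $z$ of a $k$-scheme, put $\dim z=\operatorname{trdeg}_k k(z)$. We write $\mathscr C(S,A)$ for the locally constant functions on a profinite set $S$ with values in $A$. A finite level $X'$ has $\tilde X'=\tilde X$, so it is aspherical if $X$ is.

We call a field $k$ *admissible* if it is a complete discretely valued field of characteristic zero containing $\mu_{2p}$, whose residue field is algebraic over $\mathbb F_p$ of degree not divisible by $p^\infty$. Finite extensions of admissible fields are admissible.

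Every sub-$p$-adic field embeds into an admissible field. Indeed, if $\kappa/\mathbb F_p$ is infinite algebraic of degree prime to $p$, then $W(\kappa)[1/p]$ has infinite transcendence degree over $\mathbb Q_p$.

An admissible field has $\operatorname{cd}_pk=2$ and $\operatorname{Br}(k)[p^\infty]\cong\mathbb Q_p/\mathbb Z_p$. Hence a smooth connected separated $k$-scheme $T$ of dimension $m$ has no $p$-torsion cohomology with compact support above degree $2m+2$, and
$$H_c^{2m+2}(T,\mathbb Z/p^j(m+1))\cong\mathbb Z/p^j. \tag{1.1}$$
For a connected finite étale cover of $T$, the trace map on these groups is surjective by right exactness, hence bijective.

## 2. Aspherical varieties and differential forms

This section collects the geometric consequences of our two hypotheses. The field $k$ is any field of characteristic zero.

### 2.1. Twisted products

If $X$ is aspherical, then $H^*(\Delta_X,\mathbb Z/p^j)=H^*(X_{\bar k},\mathbb Z/p^j)$.

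Let $X$, $Y$ be smooth varieties and $\alpha\colon\Pi_Y\to\Pi_X$ an isomorphism over $G_k$. Let $\Pi_Y$ act diagonally and put
$$\pi\colon Z_\alpha=(\tilde X\times_{\bar k}\tilde Y)/\Pi_Y\longrightarrow X\times_kY .$$
This is a profinite étale cover. We denote its base changes by $\pi$ as well.

**Lemma 2.1.**

1. *Sections of $Z_\alpha\to Y$ over an open $U\subset Y$ correspond to $\alpha$-equivariant $\bar k$-morphisms $\tilde Y|_U\to\tilde X$.*
2. *For $u\in H^i(\Delta_X,\mathbb Z/p^j)$, the classes $u$ and $\alpha^*u$ have the same pullback to $Z_{\alpha,\bar k}$.*
3. *Let $X$ be aspherical, let $T\to Y$ be a morphism with $T$ smooth, and let $q\colon X\times T\to T$ be the projection. Then $Rq_*\pi_*\Lambda=\Lambda$ for every $p$-primary torsion $G_k$-module $\Lambda$.*

*Proof.* We have $Z_\alpha\times_Y\tilde Y=\tilde X\times_{\bar k}\tilde Y$, so (1) is Galois descent. In (2), both pullbacks are the class attached to $\alpha^*u$ by the $\Delta_Y$-torsor $\tilde X\times_{\bar k}\tilde Y\to Z_{\alpha,\bar k}$.

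For (3), note that $X$ has a normal crossings compactification and that all ramification is tame. So $Rq_*$ of a lisse sheaf commutes with base change [SGA4½, Th. finitude, Appendice]. In the limit, the stalks of $Rq_*\pi_*\Lambda$ are $R\Gamma(\tilde X,\Lambda)=\Lambda$. ∎

### 2.2. Varieties with enough 1-forms

Having enough $1$-forms passes to generically finite dominant covers, in particular to finite levels. It also passes to products and survives extension of the base field.

It implies that $\theta^{-1}(0)\cap TX^\circ$ has dimension at most $\dim X$. So the Albanese map is generically finite onto its image, and $\bar X$ has a nonzero holomorphic form of top degree.

**Lemma 2.2.**

1. *A smooth projective variety with ample and globally generated cotangent bundle has enough $1$-forms.*
2. *If a smooth variety $X$ is quasi-finite over a product of hyperbolic curves, then some finite level is quasi-finite over a product of proper curves of genus at least $2$. This level has enough $1$-forms.*
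3. *A smooth projective surface of irregularity at least $4$ whose Albanese image is a surface of general type has enough $1$-forms.*

*Proof.* (1) The map $\theta$ is injective on each tangent space, and the induced map from the bundle of tangent lines to $\mathbb P(V_X)$ is finite. So $TX\times_{V_X}TX$ is the union of $X\times X$ and a scheme quasi-finite over $TX$.

(2) Over $\bar k$, each hyperbolic curve has a Galois étale cover of $p$-power degree whose compactification has genus at least $2$. A component of the pullback of these covers gives the required level. Its projection to a suitable set of $\dim X$ factors is dominant and generically finite. Now apply (1) to these factors.

(3) Let $X^\circ$ be the locus where the Albanese map is unramified. The Albanese image has finite stabiliser. So no nonzero constant vector field is tangent to it, and its Gauss map is generically finite [GH79, §4]. The tangent planes therefore give a two-dimensional family of lines spanning $\mathbb P(V_X)$, which has dimension at least $3$.

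The only surface with a two-dimensional family of lines is a plane. Hence these lines sweep out a threefold, and $\theta$ is generically finite. Its fibre over $0$ is $X^\circ$. The other fibres have dimension at most $1$, and their one-dimensional components fill a set of dimension at most $3$. So the fibre product has dimension at most $4$. ∎

**Proposition 2.3.** *If $X$ is aspherical and has enough $1$-forms, then $\Delta_X$ has trivial centre.*

*Proof.* We work over $\bar k$ and put $n=\dim X$. Let $I\subset A$ be the Albanese image of $\bar X$. It is not stable under a nonzero abelian subvariety $B$. Otherwise $\theta$ would have fibres of dimension at least $n$ over all of $\operatorname{Lie}B$, contradicting semismallness.

Suppose that $g\neq1$ is central. Choose a Galois finite level $X'$ on which $g$ acts nontrivially, and an equivariant smooth projective compactification $\bar X'$. Let $b\colon\bar X'\to A$ be the induced $g$-invariant map.

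By [CJ18, Theorem 1.1], the sheaf $b_*\Omega^n_{\bar X'}$ is a direct sum of torsion twists of pullbacks of M-regular sheaves on quotients $A/B$. It is torsion-free on $I$, so every nonzero summand has support $I$, and therefore $B=0$. Thus $b_*\Omega^n_{\bar X'}$ is M-regular, and so are the eigensheaves of $g$.

A nonzero M-regular sheaf has a nonzero section, by continuous global generation [PP03, Proposition 2.13] and semicontinuity. Some eigensheaf with eigenvalue different from $1$ is nonzero. Hence $g$ acts nontrivially on $H^0(\bar X',\Omega^n)\subset H^n_{\mathrm{dR}}(X')$, and so on $H^n(X',\mathbb Q_p)$.

But the latter group is $H^n(\Delta_{X'},\mathbb Q_p)$, on which a central element acts trivially. ∎

## 3. Cohomological dimension of valued fields

Here we bound the cohomological dimension of the valued points of a twisted product. In §§3–6 the field $k$ is admissible, and $\mathbf C$ is the completion of $\bar k$. A *valuation* on an extension of $k$ has rank one and extends the valuation of $k$.

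### 3.1. Divisible differentials

Let $F/k$ be a henselian valued field of finite transcendence degree, with algebraic closure $\bar F\supset\bar k$. Put $F_\infty=F(\mu_{p^\infty})$.

Let $L(F)\subset\Omega_{\bar F/k}$ be the $\mathcal O_{\bar F}$-module generated by $d\mathcal O_F$, and put
$$N(F)=\bigcap_j\,p^jL(F\bar k).$$
This is an $\bar F$-subspace of $\Omega_{\bar F/k}$.

**Proposition 3.1.** *If $N(F)$ has codimension at most $r$, then $\operatorname{cd}_pF_\infty\le r+1$.*

*Proof.* We first show that $pL(F\bar k)\subset L(F_\infty)$. Let $f\in\mathcal O_{F_\infty k'}$ with $k'/k$ finite, and put $k_j=k(\mu_{p^j})$. For large $j$, the different of $k'k_j/k_j$ divides $p$ [Tat67, §3.2].

Choose an integral basis $(e_i)$ of $k'k_j/k_j$, with dual basis $(e_i^*)$ for the trace form. Regard $f$ as an integral element of the étale $F_\infty$-algebra $F_\infty\otimes_{k_j}k'k_j$, extending it by zero to the other factors. Then
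$$pf=\sum_i\operatorname{Tr}(pe_i^*f)\,e_i ,$$
and the traces lie in $\mathcal O_{F_\infty}$. Hence $p\,df\in L(F_\infty)$. It follows that $N(F)\subset L(F_\infty)$.

Choose $t_1,\dots,t_r\in\mathcal O_F^\times$ whose logarithmic differentials span $\Omega_{\bar F/k}/N(F)$. Put
$$F'=F_\infty(t_1^{1/p^\infty},\dots,t_r^{1/p^\infty}).$$
Then $L(F')$ contains $N(F)$ and all $p^{-j}\operatorname{dlog}t_i$. So $L(F')=\Omega_{\bar F/k}$.

The module $\Omega_{\mathcal O_{\bar F}/\mathcal O_{\bar k}}$ is torsion-free [GR03, Theorem 6.5.20]. So the kernel of $\Omega_{\mathcal O_{\bar F}/\mathcal O_k}\to\Omega_{\bar F/k}$ is generated by $d\mathcal O_{\bar k}$. By [Fon82, Théorème 1], it is therefore generated by the $d\zeta$ with $\zeta\in\mu_{p^\infty}$. These roots of unity lie in $F'$, so
$$\Omega_{\mathcal O_{\bar F}/\mathcal O_{F'}}=0 .$$

This means that $F'$ is deeply ramified, so its completion is perfectoid [GR03, Proposition 6.6.6]. By tilting [Sch12, Theorem 3.7], $G_{F'}$ is the absolute Galois group of a field of characteristic $p$. Hence $\operatorname{cd}_pF'\le1$. Since $\operatorname{Gal}(F'/F_\infty)$ embeds into $\mathbb Z_p^r$, the claim follows. ∎

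**Lemma 3.2.** *If $\operatorname{cd}_pF_\infty\le r+1$, then $\operatorname{cd}_pF\le r+2$, and*
$$H^{r+2}(F,\mathbb Q_p/\mathbb Z_p(m+1))=0\qquad\text{for }m\ne r .$$

*Proof.* The group $\Gamma=\operatorname{Gal}(F_\infty/F)$ is trivial or isomorphic to $\mathbb Z_p$. This gives the first assertion, and for the second we may assume that $\Gamma\cong\mathbb Z_p$, with generator $\gamma$.

By Hochschild–Serre and the norm residue isomorphism [Voe11], the group in question is
$$\big(K^M_{r+1}(F_\infty)\otimes\mathbb Q_p/\mathbb Z_p(m-r)\big)_\Gamma .$$
The module in brackets is a union of quotients of spaces $M\otimes\mathbb Q_p(m-r)$, where $M$ is finitely generated and $\gamma$ has finite order on $M$. As $m\neq r$, no eigenvalue of $\gamma$ on such a space is a root of unity. So $\gamma-1$ is surjective. ∎

### 3.2. The Hodge–Tate map at a valued point

For a smooth variety $X$ over $k$, let $\Omega^q_{\log}(X)$ be the space of $q$-forms with logarithmic poles on a normal crossings compactification.

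**Recollection 3.3.**

1. The Hodge–Tate decomposition [Fal02] gives functorial equivariant maps
$$\mathrm{HT}\colon H^q(X_{\bar k},\mathbb Z_p(q))\otimes\mathbf C\longrightarrow\Omega^q_{\log}(X)\otimes_k\mathbf C .$$
They identify the $G_k$-invariants of the source with $\Omega^q_{\log}(X)$. We write $[\omega]$ for the invariant class corresponding to $\omega$.

2. For $q=1$, the map is induced by the local isomorphism $R^1\nu_*\hat{\mathcal O}(1)\cong\Omega^1$ that sends the Kummer class of a unit $u$ to $\operatorname{dlog}u$. Here $\nu$ is the projection from the pro-étale to the étale site [Sch13, Proposition 3.23, Lemma 3.24]. Let $K$ be the completion of $\bar k(X)$ at a generic point of the special fibre of a semistable model. At this point the isomorphism becomes $H^1(K,\hat{\bar K}(1))\cong K\otimes\Omega^1_X$, and its composite with the map from $H^1(K,\mathbb Z_p(1))=\varprojlim K^\times/K^{\times p^j}$ is the continuous extension of $\operatorname{dlog}$; see also [Hyo86].

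We need the last formula at arbitrary valued points. For $F$ as in §3.1, put
$$\hat\Omega_F=\varprojlim_j\ \Omega_{\bar F/k}\big/p^jL(F\bar k).$$
This is a $\mathbf C$-vector space, and the kernel of $\Omega_{\bar F/k}\to\hat\Omega_F$ is $N(F)$.

Every $u\in(F\bar k)^\times$ has a constant multiple with $|p|\le|u|\le1$. Thus $\operatorname{dlog}u\in p^{-1}L(F\bar k)$. By Kummer theory we obtain a $\mathbf C$-linear map
$$\operatorname{dlog}\colon H^1(F\bar k,\mathbb Z_p(1))\otimes\mathbf C\longrightarrow\hat\Omega_F .$$

**Proposition 3.4.** *Let $x\in X(F)$. After replacing $F$ by a finite extension, we have $\operatorname{dlog}(x^*[\omega])=x^*\omega$ in $\hat\Omega_F$ for all $\omega\in\Omega^1_{\log}(X)$.*

*Proof.* We may replace $k$ by finite extensions.

*Step 1: $X$ is a curve.* We use the classical description of $\mathrm{HT}$ by logarithmic derivatives, which goes back to Raynaud and Coleman.

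Choose a proper regular semistable model $\mathscr X$ on which the cusps extend to disjoint sections. Let $\mathscr K$ be its sheaf of logarithmic differentials, that is, the dualising sheaf twisted by the cusps. Put $M=H^0(\mathscr X,\mathscr K)$. For finite $k'/k$, the minimal resolution $\mathscr X'$ of the base change is a model of the same kind. Its sheaf $\mathscr K'$ is the pullback of $\mathscr K$, and
$$H^0(\mathscr X',\mathscr K'/p^j)=M\otimes\mathcal O_{k'}/p^j .$$

Let $\lambda\in H^1(X_{\bar k},\mathbb Z_p(1))$. Modulo $p^j$, it is given over some $k'$ by a line bundle on $X_{k'}$ with a trivialisation of its $p^j$-th power. Extend the line bundle to $\mathscr X'$.

Local generators on a Zariski covering $(U_i)$ of $\mathscr X'$ give units $u_i$ on $U_i\cap X_{k'}$ with Kummer class $\lambda$ mod $p^j$. The quotients $u_i/u_l$ are $p^j$-th powers of units on $U_i\cap U_l$. So the sections $\operatorname{dlog}u_i$ of $\mathscr K'$ glue modulo $p^j$. The result is independent of the choices, as one checks at the generic points of the special fibre. Letting $j$ grow, we obtain $h(\lambda)\in M\otimes\mathcal O_{\mathbf C}$.

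The point $x$ extends to an $\mathcal O_{F\bar k}$-point of some $U_i$, and $x^*\lambda$ mod $p^j$ is the class of $u_i(x)$. The sheaf $\mathscr K'$ is locally generated by logarithmic derivatives of functions invertible on $X_{k'}$. So $x^*$ maps its sections into $p^{-1}L(F\bar k)$. Thus $\operatorname{dlog}(x^*\lambda)$ and $x^*h(\lambda)$ agree modulo $p^{j-1}L(F\bar k)$ for every $j$, and they are equal.

Finally, $h(\lambda)$ and $\mathrm{HT}(\lambda)$ are algebraic forms on $X_{\mathbf C}$. By Recollection 3.3(2), they agree in the completion at a generic point of the special fibre. So they coincide. Extending scalars to $\mathbf C$ proves the claim for curves.

*Step 2: the general case.* Every logarithmic $1$-form on $X$ is the pullback of an invariant form on the semiabelian Albanese variety $G$. By functoriality we may assume $X=G$.

Choose a smooth curve $c\colon D\to G$ whose image contains the origin and generates $G$. For large $e$, the sum map $s\colon D^e\to G$ is surjective. After a finite extension of $F$ we can write $x=s(x_1,\dots,x_e)$. We have $s^*\omega=\sum\operatorname{pr}_i^*c^*\omega$, and hence $s^*[\omega]=\sum\operatorname{pr}_i^*[c^*\omega]$. Now apply Step 1 to each $x_i$. ∎

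Let $X$, $Y$ be smooth varieties over $k$, and let
$$\beta\colon H^1(X_{\bar k},\mathbb Z_p(1))\to H^1(Y_{\bar k},\mathbb Z_p(1))$$
be $G_k$-equivariant. It induces $\beta\colon\Omega^1_{\log}(X)\to\Omega^1_{\log}(Y)$ by the rule $[\beta\omega]=\beta[\omega]$. For a point $z\in X\times Y$ with projections $x$ and $y$, define
$$r(z)=\dim_{k(z)}\ \Omega_{k(z)/k}\big/\big\langle x^*\omega-y^*\beta\omega\ :\ \omega\in\Omega^1_{\log}(X)\big\rangle .$$
Note that $r(z)\le\dim z$.

**Corollary 3.5.** *Let $F$ be a henselian valued field algebraic over $k(z)$. If $x^*\lambda=y^*\beta\lambda$ in $H^1(F\bar k,\mathbb Z_p(1))$ for all $\lambda$, then $\operatorname{cd}_pF_\infty\le r(z)+1$.*

*Proof.* The number $\operatorname{cd}_pF_\infty$ is finite, so it is unchanged by finite extensions [Ser94, I, §3.3]. After such an extension, Proposition 3.4 shows that all forms $x^*\omega-y^*\beta\omega$ lie in $N(F)$. Apply Proposition 3.1. ∎

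## 4. A vanishing theorem

We now combine the bounds at the individual valued points. For a valuation $v$ on $k(z)$, let $k(z)_v$ be the henselisation.

**Proposition 4.1.** *Let $V$ be separated and of finite type over $k$, let $\mathscr F$ be a $p$-primary torsion sheaf on $V$, and let $e$ be an integer. Assume that*
$$H^j(k(z)_v,\mathscr F)=0\qquad\text{for } j>e-\dim z,$$
*for all $z\in V$ and all valuations $v$ on $k(z)$. Then $H^i_c(V,\mathscr F)=0$ for $i>e$.*

*Proof.* Extending by zero, we may assume that $V$ is proper. Its cohomology then agrees with that of the adic space $V^{\mathrm{ad}}$ [Hub96, Theorem 3.7.2]. Let $\varepsilon$ be the projection from the étale site of $V^{\mathrm{ad}}$ to the spectral space $|V^{\mathrm{ad}}|$. It suffices to prove that
$$H^i(|V^{\mathrm{ad}}|,R^j\varepsilon_*\mathscr F)=0\qquad\text{for } i>e-j .$$

Let $\xi\in V^{\mathrm{ad}}$ lie over $z\in V$. Its completed residue field is a pair $(K,K^+)$, where $K$ is the completion of $k(z)$ at a valuation $v$. By [Hub96, §§2.3–2.4 and §3.2], the stalk of $R^j\varepsilon_*\mathscr F$ at $\xi$ is
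$$H^j(\operatorname{Spa}(K,K^+),\mathscr F)=H^j(K,\mathscr F)=H^j(k(z)_v,\mathscr F).$$

The specialisations of $\xi$ correspond to valuation rings in the residue field of $v$. This field has transcendence degree at most $\dim z$ over $\mathbb F_p$. So if the stalk at $\xi$ is nonzero, the closure of $\xi$ has dimension at most $e-j$.

The support of a section of $R^j\varepsilon_*\mathscr F$ over a quasi-compact open is pro-constructible. Its closure thus consists of specialisations of its points, and has Krull dimension at most $e-j$. Consequently $R^j\varepsilon_*\mathscr F$ is a filtered union of sheaves supported on closed subsets of dimension at most $e-j$.

The cohomological dimension of a spectral space is at most its Krull dimension [Sche92, Corollary 4.6], and its cohomology commutes with filtered colimits. This proves the claim. ∎

Keep $X$, $Y$ and $\beta$ from §3.2. Let $V\to X\times Y$ be a separated quasi-finite morphism. For $z\in V$, let $r(z)$ be the value of $r$ at the image of $z$.

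**Theorem 4.2.** *Let $\pi\colon Z\to V$ be a profinite étale cover. Assume that, for all $\lambda$ and $j$, the classes $\lambda$ and $\beta\lambda$ have the same pullback to $H^1(Z_{\bar k},\mu_{p^j})$. Assume also that $\dim z+r(z)\le e$ for all $z\in V$. Then:*

1. *$H^i_c(V,\pi_*\mathbb F_p)=0$ for $i>e+2$.*
2. *If $r(z)\ne m$ for all $z\in V$, then $H^i_c(V,\pi_*\mathbb Q_p/\mathbb Z_p(m+1))=0$ for $i>e+1$.*

*Proof.* For either coefficient module $\Lambda$, the group $H^j(k(z)_v,\pi_*\Lambda)$ is the cohomology of $Z\times_V\operatorname{Spec}k(z)_v$. The underlying space of this scheme is profinite. So the group vanishes if $H^j(F,\Lambda)=0$ for each of its residue fields $F$.

Corollary 3.5 and Lemma 3.2 apply to these fields. They give vanishing for $j>r(z)+2$ in case (1), and for $j>r(z)+1$ in case (2). Now use Proposition 4.1. ∎

## 5. Construction of the graph

This section produces the rational map attached to an isomorphism of fundamental groups.

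**Theorem 5.1.** *Let $X$ and $Y$ be smooth aspherical varieties with enough $1$-forms over an admissible field $k$. Let $\alpha\colon\Pi_Y\to\Pi_X$ be an isomorphism over $G_k$. Then $\dim X=\dim Y$, and there is a unique $\alpha$-equivariant dominant rational map $\tilde Y\dashrightarrow\tilde X$ over $\bar k$.*

*Proof.* Put $n=\dim X$ and $m=\dim Y$. It suffices to treat the case $m\ge n$, since this case applied to $\alpha^{-1}$ excludes $m<n$. Put
$$\beta=\alpha^*,\qquad\Lambda=\mathbb Q_p/\mathbb Z_p(m+1),\qquad\mathscr F=\pi_*\Lambda,$$
where $\pi\colon Z_\alpha\to X\times Y$ is the twisted product.

*Step 1: the exceptional locus.* The isomorphism $\beta$ identifies $\Omega^1_{\log}(X)^\vee$ and $\Omega^1_{\log}(Y)^\vee$ with a single vector space $E$. Choose dense opens $X^\circ$ and $Y^\circ$ as in the definition of enough $1$-forms. The maps $TX^\circ\to E$ and $TY^\circ\to E$ are semismall, since the maps $\theta$ factor through them.

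For a scheme point $v$ of $E$, their fibres over $v$ thus have dimensions at most $n-\frac12\dim v$ and $m-\frac12\dim v$. Hence
$$\dim(TX^\circ\times_ETY^\circ)\le n+m .$$

Let $z\in X^\circ\times Y^\circ$. The vectors in $\Omega_{k(z)/k}^\vee$ killed by all $x^*\omega-y^*\beta\omega$ form a space of dimension $r(z)$. This space lies in the fibre of $TX^\circ\times_ETY^\circ$ over $z$. Therefore
$$\dim z+r(z)\le n+m\le2m. \tag{5.1}$$
If $\dim z+r(z)=n+m$, then $z$ is the image of a generic point of the fibre product. This happens for only finitely many $z$.

Since $r(z)\le\dim z$, a point with $r(z)=m$ satisfies $\dim z=m=n$. So there are only finitely many such points.

Let $W\subset X^\circ\times Y^\circ$ be any reduced closed subscheme of dimension at most $m$ that contains all of them. After shrinking $Y^\circ$, the map $W\to Y^\circ$ is finite étale, possibly with $W$ empty.

*Step 2: localisation.* Let $T\to Y^\circ$ be a connected finite étale cover. By (5.1) and Lemma 2.1(2), Theorem 4.2(2) applies to the complement of $W_T$ in $X^\circ\times T$, with $e=2m$. So the restriction map
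$$H_c^{2m+2}(X^\circ\times T,\mathscr F)\longrightarrow H^{2m+2}_c(W_T,\mathscr F)$$
is bijective.

Let $q^\circ$, $q$ and $w$ be the projections to $T$ from $X^\circ\times T$, $X\times T$ and $W_T$. Since $w$ is finite, restriction factors as
$$Rq^\circ_!\mathscr F\to Rq_*\mathscr F\to w_*(\mathscr F|_{W_T}).$$
The middle term is $\Lambda$ by Lemma 2.1(3). We obtain maps with bijective composite
$$H_c^{2m+2}(X^\circ\times T,\mathscr F)\xrightarrow{\ \rho\ }H^{2m+2}_c(T,\Lambda)\xrightarrow{\ \iota\ }H^{2m+2}_c(W_T,\mathscr F), \tag{5.2}$$
where $\iota$ is pullback.

*Step 3: $\rho$ is surjective.* Choose a nonzero holomorphic $n$-form $\eta$ on $\bar X$, and put $B=\bar X\smallsetminus X^\circ$.

By cohomological descent, $H^n(B_{\bar k},\mathbb Q_p)$ is a successive extension of subquotients of the cohomology of smooth proper schemes of dimension less than $n$. After tensoring with $\mathbf C$, these subquotients are sums of modules $\mathbf C(-i)$ with $i<n$. So the invariant class $[\eta]$ restricts to zero on $B$. It therefore lifts to $H^n_c(X^\circ_{\bar k},\mathbb Q_p(n))\otimes\mathbf C$.

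By Recollection 3.3(1), the class $[\eta]$ is nonzero on $X$. Both varieties are aspherical, so $\alpha^*$ is an equivariant isomorphism on cohomology. Thus $\alpha^*[\eta]$ is the class of a nonzero logarithmic $n$-form on $Y$, and it stays nonzero on $Y^\circ$. Hence, for each component $T_0$ of $T_{\bar k}$, the map
$$H^n_c(X^\circ_{\bar k},\mathbb Q_p)\to H^n(X_{\bar k},\mathbb Q_p)\xrightarrow{\alpha^*}H^n(Y_{\bar k},\mathbb Q_p)\to H^n(T_0,\mathbb Q_p)$$
is nonzero.

By Poincaré duality there are classes $u\in H^n_c(X^\circ_{\bar k},\mathbb Z_p)$ and $u'\in H_c^{2m-n}(T_0,\mathbb Z_p)$ with $\alpha^*u\cup u'\neq0$. Ignoring twists over $\bar k$, Lemma 2.1(2) shows that the map
$$H^{2m}_c((X^\circ\times T)_{\bar k},\mathscr F)\longrightarrow H^{2m}_c(T_{\bar k},\Lambda)$$
sends $p^{-j}(u\boxtimes u')$ to $p^{-j}(\alpha^*u\cup u')$ for every $j$. So this map is surjective.

The functor $H^2(k,-)$ is right exact, and it takes the target to $H_c^{2m+2}(T,\Lambda)$. By the Hochschild–Serre spectral sequence, $\rho$ is surjective. It follows from (5.2) that $\iota$ is bijective.

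*Step 4: an invariant measure.* Put $G=\pi_1(Y^\circ)$. Let $S$ be the profinite $G$-set corresponding to $Z_\alpha|_W\to Y^\circ$, and let $H\subset G$ be the open subgroup corresponding to $T$.

Apply (1.1) and the trace isomorphisms to the $H$-orbits in the finite quotients of $S$. This identifies $H_c^{2m+2}(W_T,\mathscr F)$ with the coinvariants $\mathscr C(S,\mathbb Q_p/\mathbb Z_p)_H$. The map $\iota$ becomes the map induced by the constant functions. Taking Pontryagin duals, we find:

> For every open $H\subset G$, total mass is an isomorphism from the module of $H$-invariant $\mathbb Z_p$-valued measures on $S$ onto $\mathbb Z_p$.

Let $\mu$ be the $G$-invariant measure of mass $1$. Suppose that its support contains two points. Choose a clopen set $S'$ containing exactly one of them. It is stable under some open subgroup $H$. The restrictions of $\mu$ to $S'$ and to its complement are then linearly independent $H$-invariant measures, a contradiction.

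So $\mu$ is the Dirac measure at a fixed point of $G$. Any other fixed point would give a second invariant measure of mass $1$. Therefore $Z_\alpha|_W\to Y^\circ$ has exactly one section.

*Step 5: conclusion.* First take $W$ to be the closure of the points with $r(z)=m$. By Step 4 it is nonempty, so $m=n$. By Lemma 2.1(1), the section gives an equivariant rational map $\tilde Y\dashrightarrow\tilde X$, lying over some $f\colon Y^\circ\to X$.

The generic point of the graph of $f$ has $r(z)=\dim z$. This says that $f^*\omega=\beta\omega$ for all $\omega$. These forms generically span $\Omega^1_Y$. So $f$ is generically finite, hence dominant.

For uniqueness, take two equivariant dominant rational maps and add to $W$ the graphs of the underlying maps $Y\dashrightarrow X$. After shrinking $Y^\circ$, both define sections of $Z_\alpha|_W$. They agree by Step 4. ∎

## 6. Extending birational maps

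We give one extension result for each case of Theorem A. The first is another application of the vanishing theorem.

**Proposition 6.1.** *Let $M$ be a smooth variety over an admissible field, quasi-finite over a product $P=\prod C_i$ of proper curves of genus at least $2$. Let $X\subset M$ be an aspherical dense open subset such that $\Pi_X\to\Pi_M$ is an isomorphism. Then $X=M$.*

*Proof.* Let $\pi\colon Z_{\mathrm{id}}\to M\times M$ be the twisted product for the identity of $\Pi_M$, and put $\mathscr F=\pi_*\mathbb F_p$. We apply Theorem 4.2 to $M\times M\to P\times P$ with $\beta=\mathrm{id}$.

Let $z\in P\times P$ have projections $x=(x_i)$ and $y=(y_i)$, viewed as $k(z)$-points. Let $I$ be the set of $i$ with $x_i=y_i$, and let $t$ be the transcendence degree of $k(x_i:i\in I)$.

The difference map $C_i\times C_i\to\operatorname{Jac}C_i$ is quasi-finite off the diagonal. So for $i\notin I$, the forms $x_i^*\omega-y_i^*\omega$ span the differentials of $k(x_i,y_i)$. This gives $r(z)\le t$. Also $\dim z\le\dim x+\dim y-t$, because $k(x)$ and $k(y)$ share a subfield of transcendence degree $t$. Thus $\dim z+r(z)\le\dim x+\dim y$.

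For locally closed $V_1,V_2\subset M$ and any open $V\subset V_1\times V_2$, Theorem 4.2(1) now gives
$$H^i_c(V,\mathscr F)=0\qquad\text{for } i>\dim V_1+\dim V_2+2. \tag{6.1}$$

Suppose that $X\ne M$. Shrinking $M$ outside $X$, we may assume that $B=M\smallsetminus X$ is nonempty, smooth and connected. Put $n=\dim M$, $s=\dim B$ and $c=n-s\geq 1$. Let $j$ and $i$ be the inclusions of $X\times B$ and $B\times B$ into $M\times B$, and put $\mathscr G=Rj_*j^*\mathscr F$. Since $\mu_p\subset k$, purity gives a distinguished triangle
$$\mathscr F\longrightarrow\mathscr G\longrightarrow i_*i^*\mathscr F[1-2c]\longrightarrow\mathscr F[1].$$
Restricting along the diagonal $\delta\colon B\to M\times B$, we obtain a commutative square
$$\begin{array}{ccc}
H_c^{2n+1}(M\times B,\mathscr G)&\longrightarrow&H_c^{2s+2}(B\times B,\mathscr F)\\
\downarrow&&\downarrow\\
H_c^{2n+1}(B,\delta^*\mathscr G)&\longrightarrow&H_c^{2s+2}(B,\delta^*\mathscr F).
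\end{array}$$

The top arrow is surjective, since $H_c^{2n+2}(M\times B,\mathscr F)=0$ by (6.1). The right arrow is surjective by (6.1) for the complement of the diagonal in $B\times B$. The lower right group is nonzero by (1.1), since $Z_{\mathrm{id}}$ has a section over the diagonal. So the composite map is nonzero.

On the other hand, let $q\colon M\times B\to B$ be the projection. As $\delta$ is a section of $q$, the left arrow factors through $H_c^{2n+1}(B,Rq_*\mathscr G)$. By Lemma 2.1(3), this group is $H_c^{2n+1}(B,\mathbb F_p)$. It vanishes because $2n+1>2s+2$. This is a contradiction. ∎

**Lemma 6.2.** *Over any field of characteristic zero, a rational map from a smooth variety to a smooth projective aspherical variety $X$ is a morphism.*

*Proof.* Any morphism $\mathbb P^1_{\bar k}\to X_{\bar k}$ lifts to $\tilde X$, and $H^2(\tilde X,\mu_{p^j})=0$ for all $j$. So the pullback of an ample line bundle has degree divisible by every power of $p$, and the morphism is constant. Rational maps from smooth varieties to projective varieties without rational curves are morphisms [Deb01, Corollary 1.44]. ∎

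## 7. Rigidity and descent

We now prove a birational form of Theorem A, which requires neither (a) nor projectivity, and then deduce the theorem. Write $K_X$ for the function field of $\tilde X$.

**Lemma 7.1.** *Let $X$ be a smooth aspherical variety over an admissible field $k$ that virtually has enough $1$-forms. A $\bar k$-automorphism $\varphi$ of $K_X$ that commutes with an open subgroup of $\Delta_X$ is the identity.*

*Proof.* Passing to a finite level, we may assume that $X$ has enough $1$-forms and that $\varphi$ commutes with $\Delta_X$. Then $\varphi$ induces a birational automorphism of $X_{\bar k}$. After a finite extension of $k$, this automorphism is defined over $k$. So $\varphi$ normalises $\Pi_X=\operatorname{Gal}(K_X/k(X))$.

For $g\in\Pi_X$, the commutator $g^{-1}\varphi g\varphi^{-1}$ lies in $\Delta_X$ and centralises $\Delta_X$. It is trivial by Proposition 2.3. Thus $\varphi$ commutes with $\Pi_X$. The uniqueness in Theorem 5.1, for $\alpha=\mathrm{id}$, gives $\varphi=\mathrm{id}$. ∎

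**Theorem 7.2.** *Let $X$ and $Y$ be smooth aspherical varieties over a sub-$p$-adic field $k$, and assume that both virtually have enough $1$-forms. For every isomorphism $\alpha\colon\Pi_Y\to\Pi_X$ over $G_k$, there is a unique $\alpha$-equivariant $\bar k$-isomorphism $K_X\to K_Y$.*

*Proof.* Embed $k$ into an admissible field $l$, with $\bar k\subset\bar l$. The geometric fundamental groups and our hypotheses are preserved by this base change. Let $K'_X$ and $K'_Y$ be the function fields of $\tilde X_{\bar l}$ and $\tilde Y_{\bar l}$. The group
$$\mathcal G=\Pi_Y\times_{G_k}\operatorname{Aut}(\bar l/k)$$
acts on $K'_Y$, and it acts on $K'_X$ through $\alpha$.

Choose finite levels that correspond under $\alpha$ and both have enough $1$-forms. Over a finite extension of $l$, Theorem 5.1 gives an $\bar l$-embedding $\varphi\colon K'_X\to K'_Y$ that is equivariant for an open subgroup of the arithmetic fundamental group. Applied to $\alpha^{-1}$, it gives an embedding in the other direction. The two are mutually inverse by uniqueness.

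For $g\in\mathcal G$, the map $g\varphi g^{-1}$ is again $\bar l$-linear and equivariant for an open subgroup of $\Delta_Y$. By Lemma 7.1 it equals $\varphi$. So $\varphi$ is $\mathcal G$-equivariant.

Taking invariants under $\operatorname{Aut}(\bar l/\bar k)\subset\mathcal G$ yields the required isomorphism $K_X\to K_Y$. Its uniqueness also follows from Lemma 7.1. ∎

*Proof of Theorem A.* By Lemma 2.2(2), Theorem 7.2 applies in both cases.

Two isomorphisms $Y\to X$ that induce the same conjugacy class lift to isomorphisms $\tilde Y\to\tilde X$ that are equivariant for the same $\alpha$. By Theorem 7.2 they agree. This proves injectivity.

Conversely, given $\alpha$, Theorem 7.2 yields an equivariant birational map $\tilde f\colon\tilde Y\dashrightarrow\tilde X$, lying over a birational map $f\colon Y\dashrightarrow X$. It remains to show that $f$ is an isomorphism. In case (b), apply Lemma 6.2 to $f$ and to $f^{-1}$.

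Consider case (a). The schemes $\tilde X$ and $\tilde Y$ are the normalisations of their finite levels in $K_X$ and $K_Y$. So we may pass to corresponding finite levels, and we may extend the base to an admissible field. By Lemma 2.2(2), we can then assume that each of $X$, $Y$ is quasi-finite over a product of proper curves of genus at least $2$.

Identify the function fields of $X$ and $Y$ by $f$. Rational maps from smooth varieties to such curves are morphisms. So $X$ and $Y$ are both quasi-finite, compatibly with $f$, over the product $P$ of all the curves involved. By Zariski's main theorem, both are open in the normalisation of $P$ in their common function field.

Let $M=X\cup Y$ be their union, a smooth variety quasi-finite over $P$. The covers $\tilde X$ and $\tilde Y$ glue by $\tilde f$ to a profinite étale cover of $M$. Hence $\Pi_X\to\Pi_M$ and $\Pi_Y\to\Pi_M$ are isomorphisms. Proposition 6.1 gives $X=M=Y$. ∎

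## 8. Pro-$p$ anabelian surfaces that are not polycurves

In this section $\Sigma=\{p\}$. Let $C$ be a smooth proper curve of genus $g\ge2$ over a sub-$p$-adic field. Let $\sigma$ be an automorphism of order $p$ with $e$ geometric fixed points, where $0<e\ne2g-2$. One example is the smooth model of $y^p=x^{3p}-1$ over a field containing $\mu_p$, with $e=3p$.

Let $D_1$ and $D_\sigma$ be the graphs of the identity and of $\sigma$, and put
$$U=(C\times C)\smallsetminus(D_1\cup D_\sigma).$$

**Proposition 8.1.** *The surface $U$ is aspherical, so Theorem A(a) applies to it. It is not a hyperbolic polycurve.*

*Proof.* We work over $\bar k$. Let $\Delta=\Delta_C$, and let $\Delta\sigma$ be the profinite set of lifts of $\sigma$ to the $\mathbb F_p$-acyclic scheme $\tilde C$.

*Step 1: each $h\in\Delta\sigma$ has at most one fixed point on $\tilde C$.* If $h$ has a fixed point, then $h^p=1$, because $\Delta$ acts freely. On each $h$-stable finite level, the $\langle h\rangle$-equivariant cohomology in degree $3$ agrees with that of the fixed locus. In the limit we get
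$$\mathscr C(\tilde C^h,\mathbb F_p)\cong H^3(\langle h\rangle,\mathbb F_p)=\mathbb F_p .$$

*Step 2: asphericity.* Let $U_\infty$ be the preimage of $U$ in $\tilde C\times\tilde C$. The curves $D_1$ and $D_\sigma$ meet transversally. Their preimages are $\Delta\times\tilde C$ and $\Delta\sigma\times\tilde C$. By Step 1, the profinite set $Q$ of intersection points of these preimages embeds into $\Delta\times\Delta\sigma$.

The schemes $\tilde C\times\tilde C$, $\Delta\times\tilde C$, $\Delta\sigma\times\tilde C$ and $Q$ have no higher $\mathbb F_p$-cohomology. So the Leray spectral sequence for $U_\infty\subset\tilde C\times\tilde C$ shows that $A=H^*(U_\infty,\mathbb F_p)$ satisfies
$$A^1=\mathscr C(\Delta,\mathbb F_p)\oplus\mathscr C(\Delta\sigma,\mathbb F_p),\qquad A^2=\mathscr C(Q,\mathbb F_p),\qquad A^{i}=0\ \ (i\ge3).$$
The product is $(a,b)(a',b')=(ab'-a'b)|_Q$.

Thus $A$ is a filtered colimit of algebras attached to finite bipartite graphs. Each is the exterior algebra on the vertices, modulo the products of non-adjacent vertices. Such algebras are Koszul [Frö75], so $A$ is Koszul.

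Let $N=\operatorname{Gal}(\tilde U/U_\infty)$, the maximal pro-$p$ quotient of $\pi_1(U_\infty)$. The map $H^*(N,\mathbb F_p)\to A$ is bijective in degree $1$ and injective in degree $2$. It is therefore bijective in degree $2$, as $A^2$ is spanned by products.

We use the theorem of Positselski and Vishik [PV95]. It says that the mod $p$ cohomology of a pro-$p$ group is a quadratic algebra, provided that:

- $H^2$ is spanned by products of classes in $H^1$;
- the subalgebra generated by $H^1$ has no additional relations in degree $3$;
- the quadratic algebra defined by $H^1$ and $H^2$ is Koszul.

For $N$ this quadratic algebra is $A$, and the second condition holds because $A^3=0$. So $H^*(N,\mathbb F_p)=H^*(U_\infty,\mathbb F_p)$. By dévissage, the same holds with coefficients in $\mathscr C(N,\mathbb F_p)$. This says that $\tilde U$ is $\mathbb F_p$-acyclic.

*Step 3: $U$ is not a polycurve.* Suppose that $\phi\colon U\to B$ is a family of hyperbolic curves over a hyperbolic curve. The intersection matrix of $D_1$ and $D_\sigma$ is
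$$\begin{pmatrix}2-2g&e\\ e&2-2g\end{pmatrix},$$
which is nonsingular. So $H^1(U,\mathbb Q_p)=H^1(C\times C,\mathbb Q_p)$ has no part of weight $2$. Hence $B$ has at most one cusp. In particular it has positive genus, and $\phi$ extends to a morphism $C\times C\to\bar B$.

If $B$ had a cusp, the fibre over it would be supported on $D_1\cup D_\sigma$. It would contain both curves, since each has negative self-intersection. It would then give a nonzero vector in the kernel of the matrix, which is impossible.

So $B$ is proper of genus at least $2$, and $\phi$ factors through one of the two projections. Since its fibres are connected, it is that projection up to isomorphism. But the fibres of a projection have two punctures in general and only one over a fixed point of $\sigma$. This contradicts the assumption that $\phi$ is a family of hyperbolic curves. ∎

We do not know whether some finite étale cover of $U$ is a hyperbolic polycurve.
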